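\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\pr}{\par\vspace{2mm}\noindent{\bf [Proof]}\quad}
\newcommand{\prend}{\hfill{\bf Q.E.D.}\par\vspace{2mm}}
\newcommand{\1}{{\bf 1}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\CO}{{\cal O}}
\newcommand{\CG}{{\cal G}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Tr}{{\rm Tr}\,}
\newcommand{\Spec}{{\rm Spec}\,}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prn}{Proposition}[section]
\newtheorem{lmm}{Lemma}[section]
\newtheorem{cry}{Corollary}[section]
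\newtheorem{rmk}{Remark}

\begin{document}
\title{The moonshine vertex operator algebra over an arbitrary commutative ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Carnahan's self-dual integral form $V$ of the moonshine vertex
operator algebra. We prove that $V$ is generated over $\Z$ by its weight two
space, and that its automorphism group scheme is the constant group scheme of
the Monster. Thus the full automorphism group is the Monster over every field,
including those of characteristic $2$. We then classify the forms with
unimodular weight two space over every normal Noetherian domain. Over $\Z$
there is exactly one, so that positive definiteness and Monster symmetry are
consequences of unimodularity.
\end{abstract}

\section{Introduction}
Throughout, rings are commutative and vertex algebras are graded by the
nonnegative integers. Homomorphisms and derivations preserve the grading.
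We write $RV$ for $R\otimes_{\Z}V$.

Frenkel, Lepowsky and Meurman \cite{FLM} constructed the moonshine vertex
operator algebra (VOA) $V^{\natural}$. Its full automorphism group is the
Monster simple group $\M$, see \cite{FLM}, \cite{T}. Miyamoto \cite{Mi}
built it again over $\R$ from Ising models. His main theorem gives a real
VOA with a positive definite invariant bilinear form whose full automorphism
group is $\M$. He also remarked that his method works over $\Q$. Our aim is
to remove every restriction on the ring of scalars from the determination of
the automorphism group, and to decide how far the VOA is unique over a given ring.

Much is known about existence. Borcherds and Ryba \cite{BR} obtained a
self-dual form over $\Z[1/2]$. Dong and Griess \cite{DG} obtained an
$\M$-invariant form over $\Z$. Dong, Lam and Ren \cite{DLR} developed framed
VOAs in characteristic different from $2$ and $7$. Finally, Carnahan \cite{C}
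constructed a positive definite self-dual form $V$ over $\Z$ on which $\M$
acts. Automorphism group schemes of lattice VOAs were studied by Carnahan and
Kobayashi \cite{CK}, and their representability in general by Gannon, Mader
and Pianzola \cite{GMP}. Over $\C$, the uniqueness conjecture of \cite{FLM}
for strongly rational VOAs has been proved in a recent preprint of Dong,
Jiang, Jing and Ren \cite{DJJR}.

These results leave open whether $V$ acquires new automorphisms modulo a
prime, and whether $V^{\natural}$ has other self-dual integral forms. We
answer both questions. To our knowledge, the following three theorems are new.

\vspace{2mm}\noindent{\bf Theorem 3.1}\quad
{\it $V$ is generated by $V_2$ as a vertex algebra over $\Z$.}

\vspace{2mm}\noindent{\bf Theorem 5.1}\quad
{\it For every ring $R$, $\Aut(RV)$ is the group of locally constant maps
$\Spec R\to\M$. In particular, $\Aut(FV)=\M$ for every field $F$.}

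\vspace{2mm}
For the uniqueness theorem we use the following setting. Here $R$ is a normal
Noetherian domain of any characteristic.

\vspace{2mm}\noindent{\bf Hypotheses I}\\
(1) $L=\bigoplus_{n\geq0}L_n$ is a vertex algebra over $R$, and each $L_n$ is
a finitely generated projective $R$-module.\\
(2) $\Omega\otimes_RL\cong\Omega V$ for some field $\Omega$ containing $R$.\\
(3) The pairing $L_2\times L_2\to L_0=R\1$, $(a,b)\mapsto a_3b$, is perfect.

\vspace{2mm}\noindent{\bf Theorem 6.1}\quad
{\it The isomorphism classes of vertex algebras satisfying Hypotheses I
correspond bijectively to the conjugacy classes of continuous homomorphisms
$\pi_1^{\text{\'et}}(\Spec R)\to\M$. For $R=\Z$, every such vertex algebra is
isomorphic to $V$.}

\vspace{2mm}
Hypotheses I involve no group action, no positivity, and no self-duality in
weights above two. For $R=\R$ there are three forms, and Miyamoto's VOA is
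the only positive definite one.

We now explain the method. For each prime $p$, the VOA is a sum of copies of
an orbifold $V_{\La}^{g}$ of the Leech lattice VOA, where $g$ has order prime
to $p$. The idea of comparing several Leech lattice orbifolds inside
$V^{\natural}$ comes from \cite{ALY} and \cite{C}. Modulo $p$, the weight two
vectors of $V_{\La}^g$ distinguish the orbits of $g$ on $\La/p\La$. This lets
us isolate products of lattice vertex operators along suitable paths in $\La$,
which proves generation. Next we show that there are no derivations modulo
$p$, so that the automorphism group is finite. We identify it by the
classification of finite simple groups. Uniqueness then follows from Kempf's
theorem \cite{K} and the familiar principle of invariant theory that a
stable reduction is unique.

In \S2, we collect the quoted results and compute in weight two. In \S3, we
prove Theorem 3.1. In \S4, we treat derivations. In \S5, we determine the
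automorphism group, and in \S6, we classify the forms.

\section{Notation and preliminary results}
\subsection{Notation}
\begin{tabular}{ll}
$\om$ & The Virasoro element.\\
$\partial$ & The translation operator $v\mapsto v_{-2}\1$.\\
$a\cdot b$, $(a,b)$ & $a\cdot b=a_1b$ and $(a,b)\1=a_3b$ for $a,b$ of weight two.\\
$\La$, $\Phi$ & The Leech lattice and its set of vectors of squared length $4$.\\
$p$, $q$ & A prime $p$; $q=2$ if $p$ is odd and $q=3$ if $p=2$.\\
$\zeta$, $r$ & $\zeta=e^{2\pi i/q}$ and $r=24/(q-1)$.\\
$\CO$ & A valuation ring of $\C$ with residue characteristic $p$.\\
$k$ & The residue field of $\CO$. It is algebraically closed.\\
$\bar X$ & $k\otimes_{\CO}X$ for an $\CO$-module $X$.\\
$g$ & A fixed point free isometry of $\La$ of order $q$.
\end{tabular}

\vspace{2mm}\noindent
Note that $q$ is a unit of $\CO$.

\subsection{Quoted results}
\noindent{\bf (F1)} \cite{C}\quad $V^{\natural}$ has an $\M$-invariant
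$\Z$-form $V$ containing $\1$ and $\om$. The invariant bilinear form,
normalized by $(\1,\1)=1$, is unimodular and positive definite on each $V_n$.
We have $V_1=0$ and ${\rm rank}\,V_2=196884$.

\vspace{1mm}\noindent{\bf (F2)} \cite{B}, \cite{DG}\quad Set
$S_{\be}(x)=\exp(\sum_{n>0}\be(-n)x^n/n)$ for $\be\in\La$. Let $B$ be the
$\CO$-algebra generated by the coefficients of these series. Then
$V_{\La,\CO}=\bigoplus_{\be\in\La}Be^{\be}$ is a self-dual $\CO$-form of the
lattice VOA $V_{\La}$. We have
\begin{equation}\tag{2.1}
Y(e^{\al_s},x_s)\cdots Y(e^{\al_1},x_1)\1
=\pm\prod_{i<j}(x_j-x_i)^{(\al_i,\al_j)}\prod_iS_{\al_i}(x_i)\,e^{\al_1+\cdots+\al_s}.
\end{equation}

\noindent{\bf (F3)} \cite{FLM} for $q=2$, \cite{CLS} for $q=3$\quad Lift $g$
to an automorphism of $V_{\La}$ of order $q$ with $ge^{\be}=\pm e^{g\be}$.
There is an element $z\in\M$ of class $qB$ with
$(V^{\natural})^z\cong V_{\La}^g$. We identify these two VOAs. There is an
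extraspecial $q$-subgroup $P\subseteq\M$ with center $\langle z\rangle$ such
that $P/\langle z\rangle$ acts on $V_{\La}^g$ as the character group of
$\La/(1-g)\La$, by $e^{\be}\mapsto\chi(\be)e^{\be}$. Each isometry $s$ of
$\La$ commuting with $g$ has a lift $e^{\be}\mapsto\pm e^{s\be}$ whose action
on $V_{\La}^g$ is induced by an element of $\M$.

\vspace{1mm}\noindent{\bf (F4)} \cite{CS}, \cite{W}\quad The set $\Phi$ spans
$\La$. The centralizer of $g$ in $O(\La)$, which is $Co_0$ or $6.Suz$, is
transitive on $\Phi$. There is a basis $\ep_1,\dots,\ep_r$ of $\La[1/q]$ over
$\Z[1/q][g]$ such that $(\ep_i,\ep_i)=2$ and
$$(\ep_i,g^m\ep_j)=0,\qquad \ep_i-g^m\ep_j\in\Phi\qquad(i\neq j,\ m\in\Z).$$
These are the usual coordinates of the real and the complex Leech lattice.

\vspace{1mm}\noindent{\bf (F5)} \cite{At}, \cite{GS}, \cite{J}\quad The Schur
multiplier and the outer automorphism group of $\M$ are trivial. Every proper
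subgroup has index greater than $10^{19}$. There is a subgroup $Z\cong\Z_q^2$
whose nonidentity elements all lie in the class $qB$. Over any field, $\M$
acts trivially on every module of dimension less than $196882$.

\vspace{2mm}
The operator $L(1)^j/j!$ preserves $V$, because it is adjoint to
$\partial^j/j!$. Hence the adjoint of a mode of $V$ is a $\Z$-linear
combination of modes of $V$. In particular, each $u\in V_n$ determines such a
combination $u^{\dagger}$, of degree $-n$, with
\begin{equation}\tag{2.2}
u^{\dagger}v=(u,v)\1\qquad(v\in V_n).
\end{equation}
For $a\in V_2$, the adjoint of $a_m$ is $a_{2-m}$. Since $V_1=0$, skew
symmetry gives
\begin{equation}\tag{2.3}
a_0b+b_0a=\partial(a\cdot b),\qquad a_0\om=\om_0a=\partial a\qquad(a,b\in RV_2).
\end{equation}

\begin{lmm}
If $u,v\in kV$ and $Y(u,x)v=0$, then $u=0$ or $v=0$.
\end{lmm}
\pr
By locality, $(x-y)^NY(u,x)Y(w,y)v=0$ for each $w$ and large $N$.
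Multiplication by $x-y$ is injective on $kV((x))((y))$. Hence the vectors
killed by $Y(u,x)$ form a space stable under all modes. If this space is
nonzero, it contains $\1$ by (2.2), and so $u=0$.
\prend

\subsection{The weight two space of the orbifold}
Set $U=V_{\La,\CO}^g$ and $\Tr=1+g+\cdots+g^{q-1}$. Since $q$ is a unit, $U$ is
self-dual and $U=\Tr V_{\La,\CO}$.

Set $\h=\CO\otimes\La$. For $q=3$, let $\h^{\pm}$ be the
$\zeta^{\pm1}$-eigenspaces of $g$, and let $\be^{\pm}$ be the components of
$\be\in\h$. These eigenspaces are isotropic and dual to each other. For $q=2$,
set $\h^{\pm}=\h$ and $\be^{\pm}=\be$.

Let $H$ be the span of the vectors $a=h(-1)h'(-1)\1$ with $h\in\h^+$ and
$h'\in\h^-$. The weight two part of $B$ modulo products is isomorphic to $\h$,
which has no $g$-invariants. Therefore
\begin{equation}\tag{2.4}
U_2=H\oplus\bigoplus_{\al\in\Phi/\langle g\rangle}\CO E_{\al},\qquad E_{\al}=\Tr e^{\al}.
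\end{equation}
This is the decomposition of $U_2$ into eigenspaces of $P$. Indeed, nonzero
vectors of $(1-g)\La$ have squared length at least $12$. On the other hand,
for $\al,\be\in\Phi$, some $\al-g^i\be$ has squared length at most $8$,
because $\sum_ig^i\be=0$. So distinct orbits in $\Phi$ lie in distinct nonzero
classes modulo $(1-g)\La$. In particular, $H$ is self-dual.

To $a=h(-1)h'(-1)\1$ we attach an endomorphism and a quadratic form on $\h$:
$$A_a(x)=(h,x)h'+(h',x)h,\qquad Q_a(x)=(h,x)(h',x).$$
We extend both linearly in $a$. The map $a\mapsto A_a$ is injective on
$\bar H$, and $A_{\om}=1$. The mode $a_1$ acts on $Be^{\be}$ as $Q_a(\be)$
plus the derivation $\ga(-n)\mapsto n(A_a\ga)(-n)$. We also have
\begin{equation}\tag{2.5}
a\cdot E_{\al}=Q_a(\al)E_{\al},\qquad a_0E_{\al}=\Tr\big((A_a\al)(-1)e^{\al}\big).
\end{equation}

Set $a_{\be}=\be^+(-1)\be^-(-1)\1$ and $a_{ij}=\ep_i^+(-1)\ep_j^-(-1)\1$. The
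$a_{ij}$ span $H$. We have $(a_{ij},\om)=0$ for $i\neq j$, while
$(a_{ii},\om)$ is a unit independent of $i$. Moreover, $(a,a_{\be})$ equals
$2Q_a(\be)$ if $q=2$ and $Q_a(\be)$ if $q=3$. From (2.1) we obtain
\begin{equation}\tag{2.6}
(E_{\al},E_{-\al})=\pm q,\quad
E_{\al}\cdot E_{-\al}\in\CO^{\times}a_{\al},\quad
E_{\ep_1-\ep_2}\cdot E_{\ep_2-\ep_3}=\pm E_{\ep_1-\ep_3},
\end{equation}
\begin{equation}\tag{2.7}
E_{\al}\cdot E_{\al}=\pm a_{\al}\ \ (q=2),\qquad E_{\al}\cdot E_{\al}=\pm2E_{-\al}\ \ (q=3).
\end{equation}
In the last formula, the contributing terms are
$\Tr((g^ie^{\al})_1e^{\al})$ for $i=1,2$. They are equal because this product
is commutative.

\begin{lmm}
{\rm(1)} The span of $\{a_{\al}:\al\in\Phi\}$ contains
$H_0=\{a\in H:(a,\om)\in2\CO\}$.\\
{\rm(2)} If $a\in\bar H$ and $Q_a$ is constant on $\Phi$, then $a\in k\om$.\\
{\rm(3)} Let $\be,\ga\in\La$. If $Q_a(\be)=Q_a(\ga)$ for all $a\in\bar H$ with
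$A_a$ nilpotent, then $\ga\equiv g^i\be\pmod{p\La}$ for some $i$.
\end{lmm}
\pr
For $i\neq j$, we have
$$a_{\ep_i-g^m\ep_j}=a_{ii}+a_{jj}-\zeta^{-m}a_{ij}-\zeta^ma_{ji}.$$
Letting $m$ vary, we obtain $a_{ij}$ and $a_{ii}+a_{jj}$ as linear combinations
of these vectors. This proves (1). The differences of these vectors give all
$a_{ij}$ and $a_{ii}-a_{jj}$ with $i\neq j$, and these span
$\bar H\cap\om^{\perp}$. This proves (2).

For (3), note that $A_a^2=0$ if $a=h(-1)h'(-1)\1$ and $h,h'$ span a totally
isotropic space. Such vectors span $\bar H\cap\om^{\perp}$. For $q=2$, take
$h=h'=\ep_i\pm\sqrt{-1}\ep_j$. For $q=3$, take $(h,h')=(\ep_i^+,\ep_j^-)$ and
$(\ep_i^++\ep_j^+,\ep_i^--\ep_j^-)$. Hence $a_{\be}-a_{\ga}\in k\om$. The
endomorphism attached to $a_{\be}-a_{\ga}$ has rank at most $4$, so
$a_{\be}=a_{\ga}$ in $\bar H$.

If $q=2$, this gives $\ga\equiv\pm\be$. If $q=3$, then $\La/2\La$ is a vector
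space over $\F_2[g]=\F_4$, and $\bar\h^{\pm}$ are its two extensions of
scalars to $k$. So $\be^+\otimes\be^-=\ga^+\otimes\ga^-$ gives
$\ga\in\F_4^{\times}\be$ modulo $2\La$.
\prend

\section{Generators}
We first treat the orbifold, and then compare it with $V$.

\begin{prn}
$U$ is generated by $U_2$ as a vertex algebra over $\CO$.
\end{prn}
\pr
Let $X$ be the subalgebra of $\bar U$ generated by $\bar U_2$. By Nakayama's
lemma, it is enough to prove $X=\bar U$.

\vspace{1mm}\noindent{\it Step 1.}
Let $a\in\bar H$ with $A_a$ nilpotent, and lift $a$ to $H$. The eigenvalues of
the lifted endomorphism lie in the maximal ideal of $\CO$. The eigenvalues of
the derivation $\ga(-n)\mapsto n(A_a\ga)(-n)$ are integral combinations of
them. Hence $Q_a(\be)$ is the only eigenvalue of $a_1$ on $\bar Be^{\be}$.

The projections onto the generalized eigenspaces of $a_1$ preserve $X$. By
Lemma 2.2(3), $X$ is therefore stable under the projection onto
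$\bigoplus_{\be}\bar Be^{\be}$, where $\be$ runs over the inverse image of any
one $\langle g\rangle$-orbit of $\La/p\La$.

\vspace{1mm}\noindent{\it Step 2.}
Regard $\La/p\La$ as a vector space of dimension $r$ over the field
$\F=\F_p[g]$, which is $\F_p$ or $\F_4$. For $\be\in\La$ and $\al\in\Phi$, we
say that the step $\al$ from $\be$ is {\it good} if, modulo $p\La$,
$$\be\notin\F\al\qquad\mbox{or}\qquad\be+\al\equiv0.$$
For a good step, no $\be+g^i\al$ with $g^i\neq1$ is congruent to any
$g^j(\be+\al)$. For otherwise $(1-g^j)\be\equiv(g^j-g^i)\al$. Since
$\al\not\equiv0$, this forces $g^j\neq1$, and so $\be\in\F\al$. Then
$\be+\al\equiv0$, and hence $(g^i-1)\al\equiv0$, which is false.

Suppose that $v\in\bar Be^{\be}$, $\Tr v\in X$, and the step $\al$ from $\be$
is good. Then
$$(E_{\al})_m\Tr v=\sum_{i=0}^{q-1}\Tr\big((g^ie^{\al})_mv\big)\in X.$$
Step 1 isolates the term $i=0$, so $\Tr(e^{\al}_mv)\in X$.

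Call a sequence $\al_1,\dots,\al_s$ in $\Phi$ a {\it good path} if the step
$\al_t$ from $\al_1+\cdots+\al_{t-1}$ is good for every $t\geq2$. We have
$\Tr Y(e^{\al_1},x)\1=Y(E_{\al_1},x)\1$. By induction, $\Tr$ maps all
coefficients of (2.1) into $X$ for a good path. The scalar factor in (2.1) is
invertible in $k((x_s))\cdots((x_1))$. Therefore
\begin{equation}\tag{3.1}
\Tr\Big(\prod_tS_{\al_t}(x_t)\,e^{\al_1+\cdots+\al_s}\Big)\in X[[x_1,\dots,x_s]].
\end{equation}

\noindent{\it Step 3.}
We have $S_{\al+\be}=S_{\al}S_{\be}$ and $S_{\al}(0)=1$, and $\Phi=-\Phi$ spans
$\La$. So $\bar Be^{\be}$ is spanned by the coefficients of the series
$\prod_tS_{\ga_t}(x_t)e^{\be}$, where $\ga_1,\dots,\ga_n\in\Phi$, $n\geq1$ and
$\sum\ga_t=\be$.

Fix such a sequence. Set $b_t=\ga_1+\cdots+\ga_t$, $b_0=0$ and $\de_0=0$.
Since $r>3$, we can choose $\de_1,\dots,\de_n\in\Phi$ successively so that
$$\de_t\notin\F b_{t-1}+\F b_t+\F\de_{t-1}\pmod{p\La}.$$
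We claim that
$$\de_1,\ \ga_1,\ \de_2,\ -\de_1,\ \ga_2,\ \de_3,\ -\de_2,\ \dots,\ \ga_n,\ -\de_n$$
is a good path. There are four kinds of steps to check.
\begin{itemize}
\item The step $\ga_t$ starts from $b_{t-1}+\de_t$. This lies outside
$\F b_{t-1}+\F b_t$, which contains $\ga_t$.
\item The step $\de_{t+1}$ starts from $b_t+\de_t$. This is a nonzero vector of
$\F b_t+\F\de_t$, which does not contain $\de_{t+1}$.
\item For $t<n$, the step $-\de_t$ starts from $b_t+\de_t+\de_{t+1}$, which
lies outside $\F\de_t$.
\item The last step starts from $\be+\de_n$. This lies outside $\F\de_n$
unless $\be\equiv0$, and in that case the step ends at $0$.
\end{itemize}
Apply (3.1) to this path, and set the variables attached to the $\pm\de_t$
equal to zero. We get $\Tr(\bar Be^{\be})\subseteq X$ for all $\be$, so
$X=\bar U$.
\prend

\begin{prn}
$(\CO V)^z=U$.
\end{prn}
\pr
Set $N=(\CO V)^z$. It is a self-dual form of $V_{\La}^g$, stable under the
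automorphisms in (F3). Decomposing under $P$, we have
$$N_2=H'\oplus\bigoplus\CO c_{\al}E_{\al},\qquad c_{\al}\in\C^{\times},$$
where $H'=N\cap\C H$ is self-dual. A lift of $-1$ shows that
$c_{\al}/c_{-\al}$ is a unit. Self-duality and (2.6) show that
$c_{\al}c_{-\al}$ is a unit. Hence every $c_{\al}$ is a unit.

By (2.6) and Lemma 2.2(1), $H'\supseteq H_0$. Taking duals, we get
$H'\subseteq H+\CO\om/2$. Suppose that $a+\la\om/2\in H'$ with $a\in H$. Its
$1$-mode acts in weight three as $a_1+3\la/2$. This operator preserves $N_3$,
and $a_1$ preserves $U_3$, so both have their eigenvalues in $\CO$. Hence
$3\la/2\in\CO$, and so $\la/2\in\CO$.

Thus $H'\subseteq H$, and equality holds because both are self-dual. Now
$N_2=U_2$, so $N\supseteq U$ by Proposition 3.1. Self-duality gives $N=U$.
\prend

\begin{thm}
$V$ is generated by $V_2$ as a vertex algebra over $\Z$.
\end{thm}
\pr
Let $V'$ be the subalgebra generated by $V_2$. Decompose $\CO V$ into
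eigenspaces of the group $Z$ in (F5). Each eigenspace is fixed by a
nonidentity element of $Z$, and so it lies in an $\M$-conjugate of $U$. By
Proposition 3.1, $\CO\otimes(V_n/V'_n)=0$. This holds for every $p$, so
$V'_n=V_n$.
\prend

\section{Derivations}
In the next lemma, $\om^{\perp}$ is taken in $FV_2$. It contains $\om$ in
characteristics $2$ and $3$.

\begin{lmm}
Let $F$ be a field. The $\M$-fixed subspace of $FV_2$ is $F\om$. Every
$\M$-submodule of $FV_2$ is contained in $F\om$ or contains $\om^{\perp}$.
\end{lmm}
\pr
The first assertion depends only on the characteristic, and it is well known
over $\C$. Let $a\in kV_2$ be fixed by $\M$. Since $P$ fixes $a$, we have
$a\in\bar H$. By (F3) and (F4), $Q_a$ is constant on $\Phi$. So $a\in k\om$ by
Lemma 2.2(2).

For a submodule $N$, one of $N$ and $N^{\perp}$ has dimension at most $98442$.
By (F5), that one lies in $F\om$.
\prend

\begin{lmm}
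The maps $a\mapsto a_0$ and $a\mapsto\partial a$ are injective on $kV_2$.
Every automorphism of $kV$ fixes $\om$.
\end{lmm}
\pr
The kernel of the first map is an $\M$-submodule. By (2.5), it meets $\bar H$
trivially, so it is zero by Lemma 4.1. The second map is injective because
$(\partial a)_1=-a_0$. Finally, $\om$ is the only vector of weight two whose
$0$-mode is $\partial$.
\prend

\begin{thm}
Every derivation of $kV$ is zero.
\end{thm}
\pr
By Theorem 3.1, the derivations form a finite dimensional $\M$-module. An
eigenvector of $Z$ in this module commutes with a conjugate of $z$. So it is
enough to treat a derivation $D$ commuting with $z$. Decomposing under
$P/\langle z\rangle$, we may also assume that $D$ has a degree
$\de\in\La/(1-g)\La$ on $\bar U=(kV)^z$. Note that $D$ commutes with
$\partial$, and that it is skew for the form on $kV_2$.

\vspace{1mm}\noindent{\it Step 1: $D\bar H=0$.}
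Suppose first that $\de=0$. Then $D$ preserves each summand of (2.4). Applying
$D$ to the first formula in (2.5), we see that $Q_{Da}$ vanishes on $\Phi$.
Hence $Da\in k\om$ for $a\in\bar H$. If $\de\neq0$, then either $D\bar H=0$,
or $\de$ contains some $\al\in\Phi$ and $D\bar H\subseteq kE_{\al}$.

So we may write $Da=\la(a)y$, where $\la$ is linear and $y=\om$ or
$y=E_{\al}$. When $y=\om$, choose any $\al\in\Phi$.

For $(h,h')$ in a dense open subset of $\bar\h^+\times\bar\h^-$, there is
$f\in\bar\h^+$ orthogonal to $h,h'$ with $(f,\al)\neq0$. Choose
$f'\in\bar\h^-$ orthogonal to $h,h'$ and outside the span of $h,h',\al,f$. Set
$a=h(-1)h'(-1)\1$ and $b=f(-1)f'(-1)\1$. Then $a_0b=0$, and
\begin{equation}\tag{4.1}
A_a\al\in kh+kh',\qquad A_b\al\notin kh+kh'+k\al.
\end{equation}
Applying $D$ to $a_0b=0$, we get $\la(a)y_0b+\la(b)a_0y=0$.

If $y=\om$, then (2.3) and Lemma 4.2 give $\la(a)b+\la(b)a=0$. If $y=E_{\al}$,
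then (2.3) and (2.5) give
$$\la(a)\big(Q_b(\al)\al-A_b\al\big)+\la(b)A_a\al=0.$$
In both cases, (4.1) implies $\la(a)=0$. By density, $\la=0$.

\vspace{1mm}\noindent{\it Step 2: $DE_{\be}=0$ for $\be\in\Phi$.}
By Step 1, $DE_{\be}$ is orthogonal to $\bar H$. Since $D$ is homogeneous,
$DE_{\be}=cE_{\ga}$ for some $c\in k$ and $\ga\in\Phi$. Suppose $c\neq0$. Then
(2.5) gives $Q_a(\ga)=Q_a(\be)$ for all $a\in\bar H$. By Lemma 2.2(3),
$\ga\equiv g^i\be\pmod{p\La}$. Nonzero vectors of $p\La$ have squared length
at least $4p^2$, so $\ga=\pm g^i\be$. Thus in all cases
$$DE_{\be}\in kE_{\be}+kE_{-\be}.$$

By (2.7), $w=\frac12E_{\be}\cdot E_{\be}$ lies in $U_2$. By (2.3),
$(E_{\be})_0E_{\be}=\partial w$. Reduce this identity to $k$ and apply $D$.
Using (2.3) and Lemma 4.2, we obtain
$$Dw=E_{\be}\cdot DE_{\be}.$$

If $q=2$, then $w\in\bar H$ and $DE_{\be}=cE_{\be}$ for some $c$. Hence
$ca_{\be}=0$, and $c=0$. If $q=3$, then $p=2$ and $w=\pm E_{-\be}$. The right
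side lies in $\bar H$ by (2.6) and (2.7), while the left side is orthogonal to
$\bar H$. Hence $DE_{-\be}=0$ for every $\be$.

\vspace{1mm}\noindent{\it Step 3.}
By Proposition 3.1, $D$ kills $(kV)^z$. In any eigenspace of $z$, choose an
eigenvector $u$ of $D$, with eigenvalue $c$. By Lemma 2.1, some product of $q$
copies of $u$ is nonzero. It lies in $(kV)^z$, so $qc=0$ and $Du=0$.

For $v$ in the eigenspace of $z$ with the inverse eigenvalue, we have
$Y(Dv,x)u=D(Y(v,x)u)=0$. So $Dv=0$ by Lemma 2.1. Therefore $D=0$.
\prend

\section{Automorphism group}
We call the multilinear forms
$$(a^1,\dots,a^s)\mapsto(\1,\,a^1_{m_1}\cdots a^s_{m_s}\1)\qquad(s\geq1,\ m_i\in\Z)$$
on $V_2$ the {\it correlation tensors}.

\begin{lmm}
For every ring $R$, restriction identifies $\Aut(RV)$ with the group of
elements of $GL(RV_2)$ preserving all correlation tensors. Hence
$R\mapsto\Aut(RV)$ is a closed subgroup scheme $\CG$ of $GL(V_2)$.
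\end{lmm}
\pr
Restriction is injective by Theorem 3.1. Suppose that $f$ preserves the
tensors. The monomials $a^1_{m_1}\cdots a^s_{m_s}\1$ span $RV$. The inner
product of two monomials is a value of a correlation tensor, and the form on
$RV$ is perfect. So replacing every $a^i$ by $fa^i$ preserves all linear
relations among monomials.

This defines a linear bijection $\tilde f$ with $\tilde fa_m=(fa)_m\tilde f$
for $a\in RV_2$. Since $RV_2$ generates $RV$, the map $\tilde f$ is an
automorphism.
\prend

Set $G=\CG(k)$. By Theorem 4.1, the Lie algebra of $\CG_k$ is zero, so $G$ is
finite. It contains $\M$. By Lemmas 4.1 and 4.2, $G$ acts on
$$W=\om^{\perp}/(\om^{\perp}\cap k\om),$$
and $W$ is an irreducible $\M$-module of dimension $196882$ or $196883$.

\begin{lmm}
{\rm(1)} $G$ acts faithfully on $W$.\\
{\rm(2)} If $f\in G$ centralizes $P$ and acts as a scalar on $[W,P]$, then $f=1$.
\end{lmm}
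\pr
Let $f\in G$, and let $a,b\in kV_2$ satisfy $a_0b=0$. Suppose that
$fa=a+s\om$ and $fb=b+t\om$. By (2.3),
$$0=(fa)_0(fb)=\partial(ta+sb+st\om).$$
If $a,b,\om$ are linearly independent, Lemma 4.2 gives $s=t=0$.

Let $K$ be the kernel of the action on $W$. Taking $(a,b)=(a_{12},a_{34})$, we
see that $K$ fixes $a_{12}$. The fixed space of $K$ is an $\M$-submodule, so
it contains $\om^{\perp}$ by Lemma 4.1. Since $K$ preserves the form,
$(f-1)kV_2\subseteq k\om$ for $f\in K$. Taking $(a,b)=(a_{11},a_{22})$, we see
that $K$ also fixes $a_{11}\notin\om^{\perp}$. This proves (1).

For (2), note that $P$ has order prime to $p$. Hence
$$\om^{\perp}=(\bar H\cap\om^{\perp})\oplus[kV_2,P],\qquad[kV_2,P]\cong[W,P].$$
So $f$ multiplies all $E_{\al}$ by the same scalar. This scalar is $1$ by the
last formula in (2.6). Then $f$ fixes all $a_{\al}$, and so it fixes
$\bar H\cap\om^{\perp}$ by Lemma 2.2(1). Thus $f$ is trivial on $W$, and $f=1$.
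\prend

\begin{prn}
$G=\M$.
\end{prn}
\pr
We first show that a nontrivial subgroup $S\subseteq G$ normalized by $\M$ is
irreducible on $W$. The group $\M$ permutes the homogeneous components of $W$
as an $S$-module, so there is only one by (F5). By Clifford theory,
$W=W_1\otimes W_2$, where $W_1$ is irreducible for $S$ and both factors are
projective representations of $\M$. These lift to linear representations.

If both factors had dimension greater than $1$, then $\M$ would act trivially
on both by (F5), which is absurd. If $\dim W_1=1$, then $S$ consists of
scalars, contrary to Lemma 5.2. Hence $W=W_1$.

Now let $S$ be a minimal normal subgroup of $G$. It is irreducible, so it is a
product of $m$ nonabelian simple groups with $2^m\leq\dim W$. By (F5), $\M$
normalizes each factor. So each factor is irreducible, and $m=1$.

By Schur's lemma and Lemma 5.2, $C_G(S)=1$. Since ${\rm Out}(S)$ is solvable,
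$\M\subseteq S$. We go through the finite simple groups, using the bounds on
degrees in \cite[\S\S5.3, 5.4]{KL}.

If $S=A_n$, then $n>10^{19}$. This contradicts $\dim W\geq n-2$.

If $S$ is of exceptional Lie type, it has a faithful projective representation
of degree at most $248$. This contradicts (F5).

Suppose that $S$ is classical, with natural module $W_0$ of dimension $n$. By
(F5), $n\geq196882$. If the defining characteristic is not $p$, the
Landazuri--Seitz bound \cite[Theorem 5.3.9]{KL} exceeds $2^{n/4}$, which is
larger than $\dim W$. So the defining characteristic is $p$. Since
$\dim W\leq n+1$, \cite[Proposition 5.4.11]{KL} shows that $W$ is the
extension of scalars of $W_0$, up to an automorphism of $S$.

We may therefore write
$$W_0=C_{W_0}(P)\oplus[W_0,P].$$
This sum is orthogonal when $W_0$ carries a form. The first summand has
dimension at least $\dim\bar H-2\geq142$. The quasisimple classical group of
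the first summand, extended by the identity on the second, is a nontrivial
subgroup of $S$. It centralizes $P$ and is trivial on $[W,P]$. This
contradicts Lemma 5.2(2).

Hence $S$ is sporadic, and $S=\M$ by its order. Finally,
$G\subseteq\Aut(\M)=\M$.
\prend

\begin{thm}
$\CG$ is the constant group scheme $\M$ over $\Z$. Equivalently, for every
ring $R$, $\Aut(RV)$ is the group of locally constant maps $\Spec R\to\M$.
\end{thm}
\pr
Every geometric fiber of $\CG$ is reduced and has $\M$ as its group of points.
In characteristic $p$, this follows from Theorem 4.1 and Proposition 5.1. In
characteristic zero, it follows from $\Aut(V^{\natural})=\M$ and Cartier's
theorem.

So $\CG\to\Spec\Z$ is unramified, and each of its sections is an open
immersion. The sections given by the elements of $\M$ are disjoint and cover
$\CG$.
\prend

\section{Uniqueness of forms}
We will use the following theorem of Kempf
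\cite[Theorem 3.4, Corollary 3.5]{K}. Let a connected reductive group $\Sigma$
act linearly on a finite dimensional space over an algebraically closed field.
Suppose that the orbit of $x$ is not closed. Then there is a one-parameter
subgroup $\mu$ such that $\lim_{s\to0}\mu(s)x$ exists and lies outside
$\Sigma x$, and such that the parabolic subgroup attached to $\mu$ contains
the stabilizer of $x$.

\begin{prn}
Let $R$ be a discrete valuation ring with fraction field $F$. Let
$L\subseteq FV$ be a graded vertex subalgebra over $R$ such that each $L_n$ is
a lattice in $FV_n$. If $L_2$ is unimodular, then $L=RV$.
\end{prn}
\pr
Let $\pi$ be a prime element of $R$, and let $\kappa$ be the algebraic closure
of $R/\pi R$. Since $L_0$ is a ring finite over $R$, we have $L_0=R\1$. So the
correlation tensors have coefficients in $R$ with respect to bases of both
$L_2$ and $RV_2$. The same holds for the homogeneous polynomials
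$$d_n(a)=\det(a_1|FV_n)\qquad(n=2,3),$$
because $a_1$ preserves $L_n$ for $a\in L_2$, and preserves $RV_n$ for
$a\in RV_2$.

By Lemma 5.1 and Theorem 5.1, finitely many correlation tensors have $\M$ as
their common stabilizer in $GL(\kappa V_2)$. We include the bilinear form among
them. Let $x$ be the tuple consisting of these tensors and of $d_2,d_3$, over
$\kappa$. Its stabilizer in $\Sigma=SL(\kappa V_2)$ is $\M$.

We claim that $\Sigma x$ is closed. Suppose not, and take $\mu$ as in Kempf's
theorem. Let $N$ be the sum of the positive weight spaces of $\mu$ in
$\kappa V_2$. It is nonzero because $\mu$ is a nontrivial subgroup of $SL$. It
is stable under the parabolic subgroup, and hence under $\M$.

Since the limit exists, every component of $x$ vanishes on $N$. In particular,
$N$ is totally isotropic, so $N=\kappa\om$ by Lemma 4.1. But $d_2(\om)$ is a
power of $2$ and $d_3(\om)$ is a power of $3$, and these cannot both vanish.
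This proves the claim.

Choose a basis $\{v_i\}$ of $RV_2$ and integers $n_i$ such that
$\{\pi^{n_i}v_i\}$ is a basis of $L_2$. Both lattices are unimodular, so
$\sum n_i=0$. Define a one-parameter subgroup $\la$ of $\Sigma$ by
$\la(s)v_i=s^{-n_i}v_i$.

If a coefficient of $x$ with indices $i_1,\dots,i_t$ is nonzero, then
integrality on $L_2$ gives $n_{i_1}+\cdots+n_{i_t}\geq0$. Therefore
$x_0=\lim_{s\to0}\la(s)x$ exists. It is fixed by $\la$. By the claim, it lies
in $\Sigma x$, so its stabilizer is finite. Hence all $n_i$ are zero, and
$L_2=RV_2$.

Theorem 3.1 now gives $L\supseteq RV$. For $v\in L_n$ and $u\in V_n$, we have
$(u,v)\1=u^{\dagger}v\in L_0$ by (2.2). Since $V_n$ is unimodular,
$v\in RV_n$.
\prend

\begin{thm}
Let $R$ be a normal Noetherian domain. The isomorphism classes of vertex
algebras satisfying Hypotheses I correspond bijectively to the conjugacy
classes of continuous homomorphisms $\pi_1^{\text{\'et}}(\Spec R)\to\M$. For
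$R=\Z$, every such vertex algebra is isomorphic to $V$.
\end{thm}
\pr
Let $L$ satisfy Hypotheses I, and let $F$ be the fraction field of $R$. As in
Lemma 5.1, the isomorphisms from $FV$ to $F\otimes_RL$ are represented by a
scheme of finite type over $F$. It is nonempty, and it is an $\M$-torsor by
Theorem 5.1. So we can identify $F'\otimes_RL$ with $F'V$ for some finite
Galois extension $F'/F$, with group $\Gamma$.

The natural action of $\sigma\in\Gamma$ on $F'\otimes_RL$ then takes the form
$\sigma\otimes\rho(\sigma)$ on $F'\otimes V$, where $\rho:\Gamma\to\M$ is a
homomorphism. Replacing $F'$ by the fixed field of $\ker\rho$, we may assume
that $\rho$ is injective.

Let $R'$ be the integral closure of $R$ in $F'$. It is normal and finite over
$R$. By Proposition 6.1, $R'\otimes_RL$ and $R'V$ agree at every prime of
height one. A finitely generated projective $R'$-module is the intersection of
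its localizations at these primes. Hence $R'\otimes_RL=R'V$.

Let $\sigma$ lie in the inertia group of a prime $\mathfrak q$ of $R'$. It
acts trivially on $(R'/\mathfrak q)\otimes_RL=(R'/\mathfrak q)V$, where its
action is $\rho(\sigma)$. The action of $\M$ is faithful in every
characteristic, so $\sigma=1$. Thus all inertia groups are trivial, and $R'/R$
is \'etale and Galois \cite[Expos\'e V]{SGA}. So $L=(R'V)^{\Gamma}$ is the
twist of $RV$ by $\rho$.

Conversely, every twist of $RV$ by a finite \'etale Galois cover satisfies
Hypotheses I, by descent. By Theorem 5.1, the twists are classified by
$H^1_{\text{\'et}}(\Spec R,\M)$. This is the stated set of conjugacy classes.
The last assertion follows from Minkowski's theorem that $\Spec\Z$ is simply
connected.
\prend

The next corollary is the only place where we use the preprint \cite{DJJR}.
Its Theorem 1.1 states that a strongly rational holomorphic complex VOA of
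central charge $24$ with zero weight one space is isomorphic to $V^{\natural}$.

\begin{cry}
Let $L$ be a vertex algebra over $\Z$ whose homogeneous spaces are free of
finite rank. Assume that $\C L$ is a strongly rational holomorphic VOA of
central charge $24$, that $L_1=0$, and that $L_2$ is unimodular. Then
$L\cong V$. In particular, $L$ is self-dual and positive definite, it is
generated by $L_2$, and $\Aut(L)=\M$.
\end{cry}
\pr
By \cite{DJJR}, $L$ satisfies Hypotheses I. Apply Theorem 6.1.
\prend

\begin{rmk}\rm
For $R=\R$, the three forms correspond to the classes $1A$, $2A$ and $2B$. The
twist by an involution is $(\R V)^+\oplus\sqrt{-1}(\R V)^-$, which is
indefinite in weight two. So the VOA of \cite{Mi} is $\R V$. Over a number
field $F$, a form corresponds to a homomorphism
${\rm Gal}(\overline F/F)\to\M$. It has a unimodular model at a prime exactly
when this homomorphism is unramified there.
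\end{rmk}

\begin{rmk}\rm
We have not studied modules in positive characteristic. In particular, we do
not prove that $kV$ is holomorphic for every $p$. Nor do we prove that $kV$
has no infinitesimal deformations, which would be needed to extend
Theorem 6.1 to nonreduced rings.
\end{rmk}

\end{document}
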